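\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{qst}[thm]{Question}

\newcommand{\bK}{\mathbb{K}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Th}{Th}
\renewcommand{\theenumi}{\roman{enumi}}

\title{A first order solution to Banach's hyperplane problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

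\begin{abstract}
  We construct a complete theory of infinite dimensional Banach
  spaces, real or complex, no model of which is isomorphic to its
  hyperplanes.
  In fact, every Fredholm operator on every model has index zero.
  In other words, there is a separable Banach space $X$ such that the
  spaces $X \oplus \bK^n$ have pairwise non isomorphic ultra-powers.

  As an application, we obtain two Banach spaces, each isomorphic to a
  complemented subspace of the other, which have no isomorphic
  ultra-powers.
\end{abstract}

\maketitle

\section*{Introduction}

The first order theory of a Banach space is an isometric invariant.
It may be defined either in Henson's logic \cite{HI} or in
Ben Yaacov's unbounded continuous logic, which by
\cite[Section~4]{BY} has the same elementary classes.
Linear isomorphisms enter the subject through the Banach-Mazur
perturbations of \cite[Section~7]{BY}.
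These are used there at small distances, to characterise separable
categoricity up to almost isometry.
The present paper is about large distances.
Two complete theories lie at finite Banach-Mazur distance when a model
of one is isomorphic to a model of the other.
For $\Th(E)$ and $\Th(E')$ this happens precisely when $E$ and $E'$
have isomorphic ultra-powers.
This equivalence relation goes back to Henson and Moore \cite{HM} and
to Heinrich and Henson \cite{HH}, and it is still poorly understood
(see \cite{ACCGM}).

The most basic test of such a relation is whether it can detect a
single additional dimension in an infinite dimensional space.
For isomorphism itself this is Banach's hyperplane problem, solved by
Gowers \cite{Gow94} with a space having an unconditional basis.
Later solutions include uniformly convex spaces \cite{Fer},
$C(K)$ spaces \cite{Kos,KSS} and $\mathcal L_\infty$-spaces \cite{AH}.
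In all of these the phenomenon is lost in an ultra-power.
Indeed, a space which has an unconditional basis, or non trivial type,
or no finite cotype, contains uniformly complemented copies of
$\ell_p^n$ for some $1 \leq p \leq \infty$ (see \cite{Tza,Mau}).
It therefore has an ultra-power with a complemented copy of $\ell_p$,
and such an ultra-power is isomorphic to its hyperplanes.
We show that the phenomenon can nevertheless be imposed by a first
order theory.

\begin{mainthm}
  Over each of the fields $\bK = \bR,\bC$ there is a complete theory
  $T$ of infinite dimensional Banach spaces, with no additional
  structure, such that every Fredholm operator on every model of $T$
  has index zero.
\end{mainthm}

Thus no model of $T$ is isomorphic to a proper subspace of itself of
finite codimension.
This applies to models of every density character, including saturated
ones, which have very many isometries.
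We know of no earlier infinite dimensional space none of whose
ultra-powers is isomorphic to its hyperplanes.
We also deduce that the Schroeder-Bernstein property, whose failure
for isomorphism is due to Gowers \cite{Gow96}, fails for isomorphism
of ultra-powers as well.
The usual way to produce isomorphic ultra-powers is Pe\l czy\'nski's
decomposition method, which requires an additional hypothesis such as
being isomorphic to one's square (see \cite[Section~4]{ACCGM}).
In general, then, some such hypothesis is needed.

The space we construct is an extension
$0 \to Y \to X \to Z \to 0$, in which $Y$ and $Z$, but not $X$, are
modules over every matrix algebra $M_{2^k}(\bK)$.
Certain finite dimensional inequalities and extension properties force
every operator on $X$ to respect this structure, up to a strictly
singular error.
Its index is then divisible by every power of two.
Being finite dimensional, these properties hold in all ultra-powers.

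Several ingredients have a history.
Spaces without uniformly complemented $\ell_p^n$ were first obtained
by Pisier \cite{Pis}, by iterating the push-out construction of
Kisliakov \cite{Kis} (see also \cite{BP}).
We use the same construction, and the same principle that an
inequality survives a push-out when the relevant functions can be
lifted.
Random finite dimensional spaces as a source of rigidity come from
Gluskin \cite{Glu} and Szarek \cite{Sza}.
Prescribing endomorphisms by means of distinguished subspaces is
classical in module theory \cite{Cor}, and controlling the index
through the algebra of operators is an idea of Gowers and Maurey
\cite{GM}.
Our main estimate, Proposition~\ref{prp:Lifting}, is an analytic
relative of the product expansion of random codes \cite{KP}.
Matrices with sparse rows and columns also occur in the recent
extension theorem for random subspaces of $L_1^n$ in
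\cite[Section~6]{West}.

The probabilistic estimates are collected in
Section~\ref{sec:Frames}.
In Section~\ref{sec:Cells} we turn them into finite dimensional spaces,
called \emph{cells}, and study the spaces obtained by gluing cells
together.
The extension $X$ is constructed in Section~\ref{sec:Systems},
and its operators are analysed in Section~\ref{sec:Index}.
The consequences for theories are drawn in Section~\ref{sec:Theories}.

\medskip

Operators are bounded and linear, and subspaces are closed.
We write $|\cdot|$ for the Euclidean norm of a vector and for the
Hilbert-Schmidt norm of a matrix, and $\#I$ for the cardinality of a
set.
Indices start at zero, $[N] = \{0,\ldots,N-1\}$, the $e_k$ are the unit
coordinate vectors, $1_I$ is the projection onto the coordinates in
$I$, and $\bE_i$ is the average over $i < N$.
The letter $C$ denotes constants, possibly different at each occurrence,
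which do not depend on any dimension.

\section{Random frames}
\label{sec:Frames}

We shall fix three small numbers $\rho,\delta,\kappa > 0$,
with $1/\rho$ and $1/\delta$ integers.

\begin{dfn}
  A \emph{frame} of \emph{level} $l \in \{1,2,3\}$ and
  \emph{dimension} $d$ is a family of vectors
  $\omega_i = (\varphi_i,\psi_i) \in \bR^d \times \bR^d$, $i < N$,
  all of whose coordinates are $\pm d^{-1/2}$.
  Its parameters are
  \begin{align*}
    & N = \rho^{-l} d, && t = \lfloor \kappa \sqrt d \rfloor
    && (l = 1,2), \\
    & N = d^6, && t = \lfloor d^{1/30} \rfloor && (l = 3),
  \end{align*}
  and $s = 3t^2/\delta$.
  We let $\Omega$, $\Phi$, $\Psi$ be the matrices with columns
  $\omega_i$, $\varphi_i$, $\psi_i$, respectively.
  The span of the rows of $\Omega$ is denoted $W \subseteq \bK^N$, and
  the orthogonal projection onto it is denoted $\Pi$.

  Frames are denoted $a$, $b$, and these letters are added as
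  subscripts when needed.
  A pair $(a,b)$ is \emph{admissible} if $l_a > l_b$ or $l_b = 3$.
\end{dfn}

We use two standard estimates, \cite[Theorem~4.6.1]{Ver} and the
Hanson-Wright inequality \cite{RV}.

\begin{fct}
  \label{fct:Random}
  There are universal constants $C_0,c_0 > 0$ such that for all $x > 0$:
  \begin{enumerate}
  \item
    If $M$ is an $m \times n$ matrix of independent uniform signs,
    then with probability at least $1 - 2e^{-x^2}$ we have
    $\bigl| |Mf| - \sqrt m \bigr| \leq C_0(\sqrt n + x)$
    for all unit vectors $f \in \bR^n$.
  \item
    If $\xi$ is a row of independent uniform signs and $M$ is a fixed
    real matrix, then $|\xi M \xi^T - \tr M| > x$ with probability at
    most $2\exp\bigl( -c_0 \min(x^2/|M|^2, x/\|M\|) \bigr)$.
  \end{enumerate}
\end{fct}

\begin{prp}
  \label{prp:Frames}
  For suitable $\rho,\delta,\kappa$ and all large enough $d_0$, one can
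  choose a frame of each level and each dimension $d \geq d_0$ so that:
  \begin{enumerate}
  \item \label{item:Tight}
    The eigenvalues of $\Omega\Omega^T$ lie between $N/2d$ and $2N/d$.
  \item \label{item:Spread}
    If $w \in W$ and $\#I \leq 2\delta N$ then
    $|1_I w| \leq \frac12 |w|$.
  \item \label{item:RIP}
    If $f \in \bK^N$ has at most $s$ non zero entries then
    $|\Phi f|$ and $|\Psi f|$ lie between $\frac34 |f|$ and $2|f|$.
  \item \label{item:Transverse}
    Let $(a,b)$ be admissible.
    Let $A$ be an $N_a \times N_b$ matrix with at most $s_b$ non zero
    entries in each row and at most $2\delta N_a$ in each column.
    If $a = b$, assume also that $\tr A = 0$.
    Then $|\Pi_a A \Psi_b^T| \leq \frac14 |A|$.
  \end{enumerate}
\end{prp}
\begin{proof}
  By separating real and imaginary parts we may assume that
  $\bK = \bR$.
  Choose all the frames independently and uniformly at random.
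  We shall exclude a number of events, the sum of whose probabilities
  tends to zero as $d_0 \to \infty$.
  The constants are fixed in the order $\rho,\delta,\kappa,d_0$.
  Let $\Xi = \sqrt d\, \Omega$, a matrix of signs with rows $\xi_k$,
  $k < 2d$, and note that $d \leq \rho^l N$.

  For small $\rho$, item (\ref{item:Tight}) follows from
  Fact~\ref{fct:Random}(i) applied to $\Xi^T$ with $x = \sqrt d$.
  Since $\Pi = \Xi^T(\Xi\Xi^T)^{-1}\Xi$, it implies that for every
  matrix $B$ with $N$ rows
  \begin{gather}
    \label{eq:PiXi}
    \tfrac{N}{2} |\Pi B|^2 \leq |\Xi B|^2 \leq 2N |\Pi B|^2.
  \end{gather}

  Choose $\delta \leq \rho^3/2$ so small that $[N]$ has at most
  $e^{\rho^3 N}$ subsets $I$ of size at most $2\delta N$.
  Apply Fact~\ref{fct:Random}(i), with $x^2 = 2\rho^3 N$, to the rows
  of $\Xi^T$ indexed by each such $I$.
  Outside an event of probability $2e^{-\rho^3 N}$, all these
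  submatrices have norm at most a universal multiple of
  $(\rho^l N)^{1/2}$.
  Together with (\ref{item:Tight}) this yields
  \begin{gather}
    \label{eq:Spread}
    \|\Pi 1_I\|^2 = \|1_I \Pi\|^2 \leq C_1 \rho^l
    \qquad (\#I \leq 2\delta N),
  \end{gather}
  where $C_1$ does not depend on $\rho$.
  For small $\rho$ we obtain (\ref{item:Spread}).

  For (\ref{item:RIP}) let $x = \sqrt d/(8C_0)$.
  If $\kappa$ is small and $d_0$ is large then $s \leq x^2$ and
  $\binom{N}{s} \leq e^{x^2/2}$, and in level $3$ we even have
  $s \leq d^{1/10}$.
  Now apply Fact~\ref{fct:Random}(i) to all $d \times s$ submatrices of
  $\sqrt d\, \Phi$ and $\sqrt d\, \Psi$.

  We turn to (\ref{item:Transverse}).
  Since the columns of $A$ are sparse, \eqref{eq:Spread} gives
  \begin{gather}
    \label{eq:Columns}
    |\Pi_a A|^2 \leq C_1 \rho^{l_a} |A|^2.
  \end{gather}
  If $l_b < l_a$ then $\|\Psi_b\|^2 \leq 2\rho^{-l_b}$ by
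  (\ref{item:Tight}), so $|\Pi_a A \Psi_b^T|^2 \leq 2C_1\rho|A|^2$,
  which is enough.

  Assume from now on that $l_b = 3$, and write $N = N_a$, $s = s_b$,
  $\mu = d_b^{-1/3}$.
  By Hoeffding's inequality, outside an event of probability
  $2d_b^{12}\exp(-d_b^{1/3}/2)$ the vectors $\psi_j$ of $b$ satisfy
  $|\langle \psi_j,\psi_{j'} \rangle| \leq \mu$ for all $j \neq j'$.
  Call $I \times J \subseteq [N_a] \times [N_b]$ a \emph{box} if either
  $a \neq b$ and it is the whole product, or $a = b$ and $J$ is the
  complement of $I$.
  We claim that we may arrange that
  \begin{gather}
    \label{eq:Box}
    |\Xi_a A \Psi_b^T|^2 \leq |\Xi_a A|^2 + \rho N |A|^2
  \end{gather}
  for every $A$ which is supported on a box and has at most $s$ non
  zero entries in each row.

  Fix a box and condition on the vectors $\psi_j$ of $b$, $j \in J$,
  assuming that their mutual inner products are at most $\mu$ in
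  absolute value.
  These vectors are independent of the columns of $\Xi_a$ indexed by
  $I$.
  Fix $A$ as above with $|A| = 1$, and let $A_i$ be its rows.
  Then
  \begin{gather*}
    Q(A) := |\Xi_a A \Psi_b^T|^2 - |\Xi_a A|^2
    = \sum_{k<2d_a} \xi_k B \xi_k^T,
    \qquad
    B = A(\Psi_b^T\Psi_b - 1)A^T.
  \end{gather*}
  The matrix $B$ is supported on $I \times I$ and is fixed by the
  conditioning.
  The $\psi_j$ being unit vectors, we have
  $|B_{ii'}| \leq \mu \|A_i\|_1 \|A_{i'}\|_1 \leq \mu s |A_i||A_{i'}|$.
  Hence $|B|$ and $|\tr B|$ are at most
  $\mu s \leq d_b^{-1/5} \leq \rho/4$.
  Apply Fact~\ref{fct:Random}(ii), with $x = \rho N/4$, to the direct
  sum of $2d_a \leq N$ copies of $B$.
  We find that $|Q(A)| \leq \rho N/2$ outside an event of probability
  $2\exp(-c_0 \rho^2 N d_b^{1/5}/16)$.

  There are at most $2^N$ boxes, and in each at most $N_b^{sN}$ maximal
  supports for $A$.
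  For each support, the unit sphere has a $\frac14$-net of size at most
  $9^{sN}$, and the supremum of $|Q|$ on the sphere is at most twice
  its maximum on the net.
  As $s \leq d_b^{1/10}$ and $N_b = d_b^6$, the union of all the
  exceptional events has probability at most $\exp(-N d_b^{1/10})$ when
  $d_0$ is large.
  This is summable over all pairs $(a,b)$, proving the claim.

  By \eqref{eq:PiXi}, \eqref{eq:Columns} and \eqref{eq:Box}, if $A$ has
  sparse rows and columns and is supported on a box, then
  \begin{gather}
    \label{eq:BoxFinal}
    |\Pi_a A \Psi_b^T|^2 \leq (4C_1+2)\rho |A|^2.
  \end{gather}
  This settles the case $a \neq b$.

  If $a = b$, write $A = A' + D$, where $D$ is the diagonal part.
  Then $A'$ is four times the average of $1_I A' 1_{[N] \setminus I}$
  over all $I \subseteq [N]$, and \eqref{eq:BoxFinal} applies to each
  term.
  To treat $D$, consider the fewer than $2d^2$ pointwise products
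  $N^{-1/2}\xi_k\xi_m$, $k < m < 2d$.
  These are unit vectors, and the inner product of any two of them has
  mean zero and variance $1/N = d^{-6}$.
  By Markov's inequality, their Gram matrix has norm at most $2$
  outside an event of probability $4d^{-2}$.
  The entries of $\Xi D \Psi^T$ are
  $d^{-1/2} \sum_i D_{ii}\xi_k(i)\xi_m(i)$, for $k < 2d$ and
  $d \leq m < 2d$.
  Those with $k = m$ vanish since $\tr D = 0$, and every other
  unordered pair occurs at most twice.
  Therefore $|\Xi D \Psi^T|^2 \leq 4N|D|^2/d$.
  Altogether,
  \begin{gather*}
    |\Pi A \Psi^T|
    \leq \Bigl( 4\sqrt{(4C_1+2)\rho} + \sqrt{8/d} \Bigr) |A|
    \leq \tfrac14 |A|.
    \qedhere
  \end{gather*}
\end{proof}

We fix such a choice, with $d_0$ so large that $\delta N \geq 1$ and
$t \geq 1$ throughout.
From now on the word \emph{frame} refers to one of the chosen frames.
Constants $C$ may depend on $\rho,\delta,\kappa$, but never on a frame.
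Notice that $\sqrt d \leq Ct$ in levels $1$ and $2$, and that
$t \to \infty$ with $d$ in every level.

The next lemma is the usual block decomposition argument of compressed
sensing \cite{CRT}.

\begin{lem}
  \label{lem:Blocks}
  For every frame and every $f \in \bK^N$:
  \begin{gather*}
    |\Psi f| \leq 2|f| + 2\|f\|_1/t,
    \qquad
    |\Phi f| \leq 3|\Psi f| + 8\|f\|_1/t.
  \end{gather*}
\end{lem}
\begin{proof}
  Split $f$ into blocks $f^0,f^1,\ldots$ of $t^2$ entries each (the
  last possibly shorter), in decreasing order of modulus.
  Then $|f^{k+1}| \leq \|f^k\|_1/t$.
  By Proposition~\ref{prp:Frames}(\ref{item:RIP}), both $\Phi$ and
  $\Psi$ send $f - f^0$ to a vector of length at most $2\|f\|_1/t$.
  In addition $|\Psi f^0| \leq 2|f|$ and
  $|\Phi f^0| \leq \frac83 |\Psi f^0|$.
  Both inequalities follow.
\end{proof}

\section{Cells}
\label{sec:Cells}

\begin{dfn}
  The \emph{cell} of a frame is the space $F = \bK^{2d}$ with the norm
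  \begin{gather*}
    \|x\| = \min \bigl\{ \|f\|_1 + t|x - \Omega f| \colon
    f \in \bK^N \bigr\}.
  \end{gather*}
  Its \emph{boundary} is the subspace $H = \bK^d \times \{0\}$.
\end{dfn}

Thus $\|\omega_i\| \leq 1$ and $\|x\| \leq t|x|$.
The quotient $F/H$ is $\bK^d$ with the norm
$\min_f (\|f\|_1 + t|x - \Psi f|)$.

\begin{lem}
  \label{lem:Boundary}
  We have $\|h\| \geq t|h|/8$ for all $h \in H$.
  For $d \leq k < 2d$, the image of $e_k$ in $F/H$ has norm $t$.
\end{lem}
\begin{proof}
  If $h = \Omega f + x$ then $|\Psi f| \leq |x|$, so
  $|h| \leq |\Phi f| + |x| \leq 4|x| + 8\|f\|_1/t$ by
  Lemma~\ref{lem:Blocks}.
  For the second assertion, the entries of $\Psi$ have modulus
  $d^{-1/2} \leq 1/t$, so the coordinate functionals on $F/H$ have norm
  at most $1/t$.
\end{proof}

Frames also serve to test other spaces.

\begin{dfn}
  For a frame $a$ and a Banach space $E$, let $L_a(E)$ be the space of
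  linear maps $v\colon \bK^{2d} \to E$.
  We equip it with the two norms
  \begin{gather*}
    \alpha(v) = \Bigl( \frac1d \sum_{k<2d} \|ve_k\|^2 \Bigr)^{1/2},
    \qquad
    \beta(v) = \bE_i \|v\omega_i\|.
  \end{gather*}
  The identity map, viewed as a member of $L_a(F_a)$, is denoted
  $\iota$.
\end{dfn}

Notice that $\beta(\iota) \leq 1$ while $\alpha(\iota) \geq t$.
We are going to show that, in the spaces which concern us, $\iota$ is
the only reason for which $\alpha$ may be much larger than $\beta$.

\begin{lem}
  \label{lem:Base}
  Let $E$ be a Hilbert space or a space $\ell_1(\Lambda)$, let
  $v \in L_a(E)$, and let $G \subseteq [N]$ with
  $\#G \geq (1-\delta)N$.
  Then
  \begin{gather*}
    \alpha(v) + \beta(v) \leq C\, \bE_i\, 1_G(i) \|v\omega_i\|.
  \end{gather*}
\end{lem}
\begin{proof}
  Assume first that $E$ is a Hilbert space.
  Let $m = \bE_i 1_G(i)\|v\omega_i\|$, and let $I$ consist of all $i$
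  such that $i \notin G$ or $\|v\omega_i\| > m/\delta$.
  Then $\#I \leq 2\delta N$.
  Each coordinate of $(v\omega_i)_{i<N}$ belongs to $W$, so
  Proposition~\ref{prp:Frames}(\ref{item:Spread}) gives
  \begin{gather*}
    \tfrac34 \bE_i \|v\omega_i\|^2
    \leq \bE_i\, 1_{[N] \setminus I}(i) \|v\omega_i\|^2
    \leq m^2/\delta.
  \end{gather*}
  This bounds $\beta(v)$, and also $\alpha(v)$, since
  $\alpha(v)^2 \leq 2\bE_i\|v\omega_i\|^2$ by
  Proposition~\ref{prp:Frames}(\ref{item:Tight}).
  For $\ell_1(\Lambda)$, apply the scalar case to each coordinate and
  add up.
\end{proof}

\begin{prp}
  \label{prp:Lifting}
  There is a constant $K$ with the following property.
  If $(a,b)$ is admissible then every $v \in L_a(F_b/H_b)$ has a
  lifting $\lambda\iota + v' \in L_a(F_b)$ such that
  \begin{gather*}
    |\lambda| + \alpha(v') + \beta(v') \leq K\beta(v),
  \end{gather*}
  where the term $\lambda\iota$ is absent unless $a = b$.
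\end{prp}
\begin{proof}
  In this proof $N$, $\Pi$ and $\omega_i$ refer to $a$, while $t$, $s$,
  $\Omega$ and $\Psi$ refer to $b$.
  For a matrix with $N$ rows, $\|\cdot\|_2$ denotes $N^{-1/2}|\cdot|$.
  Assume that $\beta(v) = 1$, and write $v\omega_i = \Psi f_i + h_i$
  with $\|f_i\|_1 + t|h_i| = \|v\omega_i\|$.
  Define
  \begin{gather*}
    G = \bigl\{ i \colon \|v\omega_i\| \leq 1/\delta \bigr\},
    \qquad
    J = \bigl\{ j \colon \bE_i |f_{ij}| > \delta/t^2 \bigr\}.
  \end{gather*}
  Then $\#G \geq (1-\delta)N$ and $\#J \leq t^2/\delta$.

  For $i \in G$ split $f_i = B_i + A_i + r_i$.
  Here $B_i = 1_J f_i$, the vector $A_i$ consists of the entries
  outside $J$ of modulus greater than $t^{-2}$, and $r_i$ is the rest.
  We have $\|r_i\|_1 \leq 1/\delta$ and $|r_i|^2 \leq 1/(\delta t^2)$.
  By Lemma~\ref{lem:Blocks}, letting $\Delta_i = h_i + \Psi r_i$,
  \begin{gather}
    \label{eq:Split}
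    v\omega_i = \Psi(A_i + B_i) + \Delta_i,
    \qquad |\Delta_i| \leq C/t
    \qquad (i \in G).
  \end{gather}
  For $i \notin G$ let $A_i$, $B_i$ and $\Delta_i$ be zero, and let $A$
  and $\Delta$ be the matrices with rows $A_i$ and $\Delta_i$.
  Then $A$ has at most $t^2/\delta$ non zero entries in each row and,
  by the definition of $J$, at most $\delta N$ in each column.

  If $a = b$, let $\lambda$ be the average of $A_{ii}$ over
  $i \in G \setminus J$, so $|\lambda| \leq 1/\delta$.
  Subtract from $v$ the image of $\lambda\iota$, which sends $\omega_i$
  to $\lambda\Psi e_i$.
  Accordingly, subtract $\lambda e_i$ from $A_i$ for
  $i \in G \setminus J$ and from $B_i$ for $i \in G \cap J$.
  Now $\tr A = 0$, and \eqref{eq:Split} still holds.

  In either case $A$ satisfies the hypotheses of
  Proposition~\ref{prp:Frames}(\ref{item:Transverse}).
  Moreover, $A_i$ is supported outside $J$, the union of its support
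  with $J$ has size at most $s$, the vector $B_i$ is supported in $J$,
  and $\bE_i\|B_i\|_1 \leq C$.

  Let $R$ be the orthogonal projection of $\bK^{d_b}$ onto the
  orthogonal complement of $\Psi(\bK^J)$.
  Since $\Psi$ is injective on $\bK^J$, we may write
  $v = \Psi v_1 + v_2$ where $v_1 \in L_a(\bK^J)$ and $v_2 = Rv$.
  Let $V$ be the matrix with rows $v_2\omega_i$.
  Then $\Pi V = V$, and by \eqref{eq:Split},
  \begin{gather*}
    1_G V = (A\Psi^T + \Delta)R^T.
  \end{gather*}
  We have $R\Psi A_i = \Psi(A_i - g)$ for some $g \in \bK^J$, so
  $|R\Psi A_i| \geq \frac34|A_i|$ by
  Proposition~\ref{prp:Frames}(\ref{item:RIP}).
  Hence
  \begin{gather*}
    \tfrac34\|A\|_2 \leq \|V\|_2 + \|\Delta\|_2.
  \end{gather*}
  On the other hand $V = \Pi 1_G V + \Pi 1_{[N] \setminus G} V$, so
  items (\ref{item:Transverse}) and (\ref{item:Spread}) of the same
  proposition give
  \begin{gather*}
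    \|V\|_2 \leq \tfrac14\|A\|_2 + \|\Delta\|_2 + \tfrac12\|V\|_2.
  \end{gather*}
  These two inequalities imply that $\|A\|_2$ and $\|V\|_2$ are at most
  $12\|\Delta\|_2 \leq C/t$.

  For $i \in G$ we have
  $\Psi(v_1\omega_i - B_i) = (1-R)(\Psi A_i + \Delta_i)$, whence
  $\frac34|v_1\omega_i - B_i| \leq 2|A_i| + |\Delta_i|$.
  It follows that
  \begin{gather*}
    \bE_i\, 1_G(i) \|v_1\omega_i\|_1
    \leq \bE_i\|B_i\|_1 + (\#J)^{1/2}\, C/t \leq C.
  \end{gather*}
  By Lemma~\ref{lem:Base}, $\alpha(v_1) + \beta(v_1) \leq C$ in
  $\ell_1(J)$, and $\alpha(v_2) + \beta(v_2) \leq C/t$ in the Euclidean
  norm.
  The map $v' = \Omega v_1 + (0,v_2)$ lifts $v$ and satisfies
  $\|v'x\| \leq \|v_1x\|_1 + t|v_2x|$, so it is as required.
\end{proof}

We fix $\eta = 1/(2K+2)$.

\begin{dfn}
  Let $E$ be a Banach space.
  Let $(F_c,H_c)$ be a family of cells with their boundaries, frames
  being allowed to repeat, and let $u_c\colon H_c \to E$ be operators of
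  norm at most $\eta$, for the norm induced from $F_c$.
  The space obtained by \emph{attaching} these cells along the $u_c$ is
  \begin{gather*}
    E' = \Bigl( E \oplus \bigoplus_c F_c \Bigr)_{\ell_1} \Big/ \;
    \overline{\operatorname{span}}\,
    \{ u_c h - h \colon h \in H_c \}.
  \end{gather*}
  A \emph{complex} is a space obtained from some $\ell_1(\Lambda)$ by a
  transfinite sequence of such steps, taking the completed union at
  limit stages.
\end{dfn}

Since $\eta \leq 1$, the space $E$ embeds isometrically in $E'$.
The natural map $j_c\colon F_c \to E'$ is a contraction extending
$u_c$, and $E'/E$ is the $\ell_1$-sum of the spaces $F_c/H_c$.
To give a contraction from $E'$ is to give contractions from $E$ and
from each $F_c$ which agree along the $u_c$.

\begin{thm}
  \label{thm:Complex}
  Let $E$ be a complex, and let $a$ be a frame such that $(a,b)$ is
  admissible for every frame $b$ used in $E$.
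  Then every $v \in L_a(E)$ can be written as
  \begin{gather*}
    v = \sum_c \lambda_c j_c + v',
    \qquad
    \sum_c |\lambda_c| + \alpha(v') \leq C\beta(v),
  \end{gather*}
  where the sum is finite and involves only cells whose frame is $a$.
  The constant depends neither on $E$ nor on $a$.
\end{thm}
\begin{proof}
  Let $\alpha^*(v)$ be the infimum of $\sum|\lambda_c| + \alpha(v')$
  over all such decompositions.
  This is a semi-norm, continuous since it is bounded by $\alpha$.
  Let $L \geq 2K$ be at least the constant of Lemma~\ref{lem:Base}.
  We show by induction that $\alpha^*(v) \leq L\beta(v)$ whenever the
  range of $v$ lies in a given stage of the construction.
  The first stage is Lemma~\ref{lem:Base}, and limit stages follow by
  continuity.

  Suppose that $E_1$ is obtained by attaching cells to $E_0$, and let
  $v \in L_a(E_1)$ and $\varepsilon > 0$.
  Write $v\omega_i = x_i + \sum_c j_c f_{ci}$, with $x_i \in E_0$ and
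  $f_{ci} \in F_c$, in such a way that the numbers
  $m = \bE_i\|x_i\|$ and $m_c = \bE_i\|f_{ci}\|$ satisfy
  $m + \sum m_c \leq \beta(v) + \varepsilon$.
  The component of $v$ in $F_c/H_c$ sends $\omega_i$ to the class of
  $f_{ci}$.
  By Proposition~\ref{prp:Lifting} it has a lifting
  $v_c \in L_a(F_c)$ with
  \begin{gather*}
    \beta(v_c) \leq Km_c, \qquad \alpha^*(j_cv_c) \leq Km_c.
  \end{gather*}
  The map $v_0 = v - \sum j_cv_c$ takes its values in $E_0$.
  As $f_{ci} - v_c\omega_i \in H_c$, we have
  \begin{gather*}
    v_0\omega_i = x_i + \sum_c u_c(f_{ci} - v_c\omega_i),
  \end{gather*}
  so $\beta(v_0) \leq m + \eta(1+K)\sum m_c = m + \frac12\sum m_c$.
  By the induction hypothesis,
  \begin{gather*}
    \alpha^*(v) \leq Lm + (L/2 + K)\sum_c m_c
    \leq L\bigl( \beta(v) + \varepsilon \bigr).
    \qedhere
  \end{gather*}
\end{proof}

\section{Rigid systems}
\label{sec:Systems}

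In the algebraic tensor product of countably many copies of
$M_2(\bR)$, consider the involutions
$\bigl(\begin{smallmatrix} 0 & 1 \\ 1 & 0 \end{smallmatrix}\bigr)$ and
$\bigl(\begin{smallmatrix} 1 & 0 \\ 0 & -1 \end{smallmatrix}\bigr)$
in each of the factors.
Let $\Gamma$ be the group they generate, and $\Gamma_k$ the subgroup
generated by those in the first $k$ factors.
Then $\Gamma_k$ is finite and contains $-1$, and its elements, taken up
to sign, form a basis of $M_{2^k}(\bK)$.
Let $\cP$ be the countable set of idempotents $\frac12(1 \pm g)$, where
$g$ ranges over the generators.

A \emph{module} will mean a Banach space on which $\Gamma$ acts by
linear isometries, with $-1$ acting as minus the identity.
Each $P \in \cP$ acts on a module as a contractive projection.

We give each frame of level $3$ a \emph{label}, of the form
$(P,\text{lower})$ or $(P,\text{upper})$ with $P \in \cP$, in such a
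way that every label is given to infinitely many frames.

\begin{dfn}
  A \emph{system} consists of Banach spaces $X$ and $Z$, a map
  $q\colon X \to Z$ identifying $Z$ isometrically with $X/Y$, where
  $Y = \ker q$, and module structures on $Y$ and on $Z$.
  No action on $X$ is assumed.
  For each frame $a$ of level $2$ or $3$ we let
  \begin{gather*}
    X_a =
    \begin{cases}
      Y & \text{if $a$ has level $2$}, \\
      PY & \text{if $a$ has label $(P,\text{lower})$}, \\
      q^{-1}(PZ) & \text{if $a$ has label $(P,\text{upper})$}.
    \end{cases}
  \end{gather*}
  The system is \emph{rigid} if there is a constant $C$ such that the
  following hold, for all such $a$ and all $n$:
  \begin{enumerate}
  \item[(R1)]
    Every $u\colon \ell_2^d \to X_a$ extends to some $v \in L_a(X)$,
    in the sense that $ve_k = ue_k$ for $k < d$, such that
    $\beta(v) \leq C\|u\|/t$.
  \item[(R2)]
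    Every $v \in L_a(X)$ satisfies
    \begin{gather*}
      \Bigl( \frac1d \sum_{k<d} \dist(ve_k,X_a)^2 \Bigr)^{1/2}
      \leq C\beta(v).
    \end{gather*}
  \item[(R3)]
    Every $u\colon \ell_2^n \to Z$ lifts to an operator into $X$ of
    norm at most $C\|u\|$.
  \end{enumerate}
\end{dfn}

\begin{lem}
  \label{lem:Preservation}
  Ultra-powers and biduals of rigid systems are rigid.
  In the bidual of a rigid system, every operator from a Hilbert space
  into $Z^{**}$ lifts to $X^{**}$.
\end{lem}
\begin{proof}
  Both constructions preserve systems, and take $X_a$ to its
  ultra-power and to its bidual, respectively.
  Each axiom concerns maps with a fixed finite dimensional domain, so
  it passes to ultra-powers coordinate by coordinate.

  For any Banach space $E$, a contraction $\ell_2^n \to E^{**}$ is a
  pointwise weak$^*$ limit of contractions into $E$, by local
  reflexivity.
  Thus (R1) and (R3) pass to the bidual by weak$^*$ compactness.
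  Goldstine's Theorem, applied to $W \otimes X \subseteq \ell_1^N(X)$,
  shows that the $\beta$-unit ball of $L_a(X)$ is weak$^*$ dense in
  that of $L_a(X^{**})$.
  The distance to $X_a^{**}$ is weak$^*$ lower semi-continuous, so (R2)
  passes as well.
  For the last assertion, lift the restrictions of the operator to
  finite dimensional subspaces using (R3), and take a weak$^*$ limit
  along an ultra-filter.
\end{proof}

To construct a rigid system we need to attach cells equivariantly.
Fix a set $\Sigma \ni 1$ of representatives for $\Gamma/\{\pm1\}$.
For a Banach space $E$ let
\begin{gather*}
  \Gamma[E] = \Bigl( \bigoplus_{\sigma\in\Sigma} \sigma E \Bigr)_{\ell_1}
\end{gather*}
be the free module over $E$, on which $\Gamma$ acts by permuting the
summands and changing signs.
We identify $E$ with the summand indexed by $1$.
Every contraction from $E$ to a module extends uniquely to an
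equivariant contraction from $\Gamma[E]$.

If $E$ is a module, to \emph{attach an orbit} $c$ along
$u_c\colon H \to E$ is to attach one copy of $F$ along $\sigma u_c$ for
each $\sigma \in \Sigma$.
The result of attaching a family of orbits is the quotient of the
module $(E \oplus \bigoplus_c \Gamma[F_c])_{\ell_1}$ by an invariant
subspace, so it is again a module.
The maps associated with the cells of the orbit $c$ are $\sigma j_c$,
where $j_c$ corresponds to $\sigma = 1$.

\begin{thm}
  \label{thm:Existence}
  There exists a rigid system in which $X$ is infinite dimensional.
\end{thm}
\begin{proof}
  We build two complexes, each in $\aleph_1$ stages.
  Every stage will have cardinality at most $\fc = 2^{\aleph_0}$.
  The union of the stages is then complete, and each of its finite
  dimensional subspaces lies in some stage.

  \emph{The module $Z$.}
  Start with the zero module, and attach $\fc$ orbits for each frame $b$
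  of level $3$, along the zero map.
  The result contains, isometrically, an $\ell_1$-sum of $\fc$ copies of
  each of the spaces $F_b/H_b$.
  We call these the \emph{reserved} copies.
  At each later step attach an orbit for every frame $b$ of level $1$
  or $3$ and every operator of norm at most $\eta$ from $H_b$ into the
  current stage.
  Let $Z$ be the union.
  For these frames, every operator $H_b \to Z$ of norm at most $\eta$
  extends to a contraction $F_b \to Z$.

  \emph{The space $X$.}
  Form $\Gamma[Z]$ from the Banach space $Z$, disregarding the module
  structure of the latter.
  We construct a module $\tilde X$ together with an equivariant
  contraction $\tilde q\colon \tilde X \to \Gamma[Z]$.
  Start with $\Gamma[\ell_1(B_Z)]$, where $B_Z$ is the unit ball, and
  with the map induced by the canonical quotient map
  $\ell_1(B_Z) \to Z$.

  At every stage we have a system, in which $X = \tilde q^{-1}(Z)$ and
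  $q$ is the restriction of $\tilde q$.
  Here $Y = \ker\tilde q$ is a submodule of $\tilde X$, and $Z$ carries
  the module structure constructed in the previous paragraph.
  For every frame $a$ of level $2$ or $3$, and every operator
  $u_c\colon H_a \to X_a$ of norm at most $\eta$ into the current
  stage, attach an orbit $c$ to $\tilde X$.
  Extend $\tilde q$ equivariantly by setting $\tilde q j_c = r_c$,
  where $r_c\colon F_a \to Z$ is the following contraction extending
  $qu_c$.
  \begin{itemize}
  \item If $a$ has level $2$ then $qu_c = 0$, and $r_c = 0$.
  \item If $a$ has a lower label then $qu_c = 0$, and $r_c$ is the
    quotient map onto a reserved copy of $F_a/H_a$.
    We use a different copy for each orbit, which is possible since
    there are at most $\fc$ orbits in all.
  \item If $a$ has an upper label then $r_c$ is any contraction
    extending $qu_c$.
    One exists by the construction of $Z$.
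  \end{itemize}
  Let $\tilde X$ be the union of the stages, and consider the system it
  defines.
  Since $Z$ is infinite dimensional, so is $X$.

  \emph{Axiom (R1).}
  Let $u\colon \ell_2^d \to X_a$ be a contraction.
  By Lemma~\ref{lem:Boundary}, the operator $(\eta t/8) u$ has norm at
  most $\eta$ on $H_a$, so it is equal to some $u_c$.
  The range of $j_c$ lies in $X$, since that of $r_c$ lies in $Z$.
  Take $v = 8j_c/(\eta t)$.

  \emph{Axiom (R3).}
  Let $u\colon \ell_2^n \to Z$ be a contraction.
  Extending it by zero, we may assume that $n = d$ is the dimension of
  a frame of level $1$.
  As above, $u$ extends to $v\colon \bK^{2d} \to Z$ with
  $\|v\omega_i\| \leq 8/(\eta t)$.
  Choose $x_i \in X$ with $qx_i = v\omega_i$ and
  $\|x_i\| \leq 9/(\eta t)$.
  For $h \in H$ let $f(h) = \Omega^T(\Omega\Omega^T)^{-1}h$.
  Then $\Omega f(h) = h$, and
  $\|f(h)\|_1 \leq \sqrt N |f(h)| \leq \sqrt{2d}\,|h|$ by
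  Proposition~\ref{prp:Frames}(\ref{item:Tight}).
  The operator $h \mapsto \sum_i f(h)_i x_i$ lifts $u$, and its norm is
  at most $9\sqrt{2d}/(\eta t) \leq C$.

  \emph{Axiom (R2).}
  Let $v \in L_a(X)$.
  Assume first that $a$ has level $2$.
  The complex $Z$ only uses frames of levels $1$ and $3$, so
  Theorem~\ref{thm:Complex} applies to it, with an empty sum.
  Thus $\alpha(qv) \leq C\beta(qv) \leq C\beta(v)$, which gives (R2).

  Assume now that $a$ has level $3$.
  Theorem~\ref{thm:Complex}, applied to $\tilde X$, gives
  \begin{gather}
    \label{eq:Decomposition}
    v = \sum_{c,\sigma} \lambda_{c\sigma}\, \sigma j_c + v',
    \qquad \alpha(v') \leq C\beta(v),
  \end{gather}
  where $c$ ranges over the orbits of frame $a$.
  Let $p\colon \Gamma[Z] \to Z$ be the projection onto the summand
  indexed by $1$.
  Both $p$ and $1-p$ are contractions.

  If $a$ has label $(P,\text{upper})$, apply $p\tilde q$ to
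  \eqref{eq:Decomposition} to obtain
  $qv = \sum_c \lambda_{c1} r_c + p\tilde q v'$.
  For $k < d$ we have $r_ce_k = qu_ce_k \in PZ$.
  Therefore
  \begin{gather*}
    \dist(ve_k,X_a) = \dist(qve_k,PZ) \leq \|v'e_k\|,
  \end{gather*}
  and (R2) follows.

  If $a$ has a lower label, apply $(1-p)\tilde q$ instead.
  This map vanishes on $X$, so
  \begin{gather*}
    \sum_{c,\ \sigma \neq 1} \lambda_{c\sigma}\, \sigma r_c
    = -(1-p)\tilde q v'.
  \end{gather*}
  Let $m = \sum_{c,\ \sigma\neq1} |\lambda_{c\sigma}|$.
  The ranges of the maps $\sigma r_c$ span an $\ell_1$-sum in
  $\Gamma[Z]$.
  By Lemma~\ref{lem:Boundary}, the left hand side sends $e_k$, for
  each $d \leq k < 2d$, to a vector of norm $tm$.
  Hence $tm \leq \alpha(v')$.
  For $k < d$ we have $j_ce_k = u_ce_k \in X_a$ and
  $\|\sigma j_ce_k\| \leq t$, so \eqref{eq:Decomposition} yields
  \begin{gather*}
    \dist(ve_k,X_a) \leq tm + \|v'e_k\| \leq \alpha(v') + \|v'e_k\|.
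  \end{gather*}
  Again (R2) follows.
\end{proof}

\section{The index}
\label{sec:Index}

For an operator $S$ with domain $E$ let
\begin{gather*}
  \pi_2^{(n)}(S) = \sup \Bigl\{
  \Bigl( \sum_{k<n} \|Sue_k\|^2 \Bigr)^{1/2} \colon
  u\colon \ell_2^n \to E,\ \|u\| \leq 1 \Bigr\}.
\end{gather*}
This increases with $n$, and $S$ is \emph{$2$-summing} when it remains
bounded.
The sequence $\pi_2^{(n)}(S)/\sqrt n$ is non increasing, as one sees by
keeping the largest terms of the sum.
We call $S$ \emph{small} if this sequence tends to zero.
Small operators form an operator ideal which contains the $2$-summing
ones.
By Dvoretzky's Theorem they are strictly singular.

We use the following two classical results, for which see
\cite[Proposition~2.c.10]{LT} and \cite[Chapters 2 and 4]{DJT},
respectively.

\begin{fct}
  \label{fct:Operators}
  \begin{enumerate}
  \item
    (Kato)
    The sum of a Fredholm operator and a strictly singular one is
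    Fredholm, with the same index.
  \item
    (Pietsch)
    Every $2$-summing operator from a subspace $Y \subseteq X$ to a
    space $Z$ is the restriction of a product $R_2R_1$, where
    $R_1\colon X \to \cH$ is $2$-summing, $\cH$ is a Hilbert space, and
    $R_2\colon \cH \to Z$ is bounded.
  \end{enumerate}
\end{fct}

\begin{lem}
  \label{lem:Invariance}
  Let $S$ be any operator on the space $X$ of a rigid system.
  Then the operator $Y \to Z$ induced by $S$ is $2$-summing, and the
  operator $X_a \to X/X_a$ induced by $S$ is small for every frame $a$
  of level $3$.
\end{lem}
\begin{proof}
  Let $a$ have level $2$ or $3$, and let $S_a\colon X_a \to X/X_a$ be
  the induced operator.
  Given a contraction $u\colon \ell_2^d \to X_a$, extend it to $v$ by
  (R1), and apply (R2) to $Sv$.
  This yields
  \begin{gather*}
    \pi_2^{(d)}(S_a) \leq C^2 \|S\| \sqrt d/t.
  \end{gather*}
  The same operator $S_a$ arises from frames of arbitrarily large
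  dimension.
  In level $2$ the ratio $\sqrt d/t$ is bounded, and in level $3$ we
  have $t \to \infty$.
\end{proof}

\begin{lem}
  \label{lem:Module}
  Let $S$ be a Fredholm operator on a module, such that $(1-P)SP$ is
  small for every $P \in \cP$.
  Then $\ind S = 0$.
\end{lem}
\begin{proof}
  The set $\cP$ is closed under $P \mapsto 1-P$, so
  $SP - PS = (1-P)SP - PS(1-P)$ is small.
  Thus $S$ commutes modulo small operators with every generator of
  $\Gamma$, and therefore with every element.
  The average $S_k$ of $\gamma^{-1}S\gamma$ over $\gamma \in \Gamma_k$
  is then a small perturbation of $S$, so it is Fredholm with the same
  index.
  It commutes with $\Gamma_k$, so $M_{2^k}(\bK)$ acts unitally on its
  kernel and on its cokernel.
  Their dimensions are therefore multiples of $2^k$.
  Hence $2^k$ divides $\ind S$ for every $k$.
\end{proof}

\begin{thm}
  \label{thm:Index}
  Every Fredholm operator on the space $X$ of a rigid system has index
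  zero.
\end{thm}
\begin{proof}
  Passing to the second adjoint does not change the index.
  By Lemma~\ref{lem:Preservation} we may therefore assume that every
  operator from a Hilbert space into $Z$ lifts to $X$.

  We first show that every operator $S$ on $X$ has a small perturbation
  which leaves $Y$ invariant.
  By Lemma~\ref{lem:Invariance} and Fact~\ref{fct:Operators}(ii), the
  operator $qS$ agrees on $Y$ with a product $R_2R_1$ as described
  there.
  Lift $R_2$ to $\hat R_2\colon \cH \to X$.
  Then $S - \hat R_2R_1$ is the desired perturbation.

  An operator $S$ which leaves $Y$ invariant induces operators $S_Y$ on
  $Y$ and $S_Z$ on $Z$.
  If $S$ is small then so are both of these: for $S_Y$ this is clear,
  and for $S_Z$ it follows from $S_Zq = qS$ and (R3).

  Now let $S$ be Fredholm, and choose $S'$ such that $SS' - 1$ and
  $S'S - 1$ have finite rank.
  After small perturbations, which do not affect $\ind S$, both $S$ and
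  $S'$ leave $Y$ invariant, and $SS' - 1$ and $S'S - 1$ are small.
  By the previous paragraph and Fact~\ref{fct:Operators}(i), the
  products $S_YS'_Y$ and $S'_YS_Y$ are Fredholm.
  Hence $S_Y$ is Fredholm, and similarly so is $S_Z$.
  By the snake lemma,
  \begin{gather*}
    \ind S = \ind S_Y + \ind S_Z.
  \end{gather*}

  It remains to check that Lemma~\ref{lem:Module} applies to $S_Y$ and
  to $S_Z$.
  Fix $P \in \cP$.
  If $a$ has label $(P,\text{lower})$ and $y \in PY = X_a$ then
  $\|(1-P)S_Yy\| \leq \dist(Sy,X_a)$.
  So $(1-P)S_YP$ is small by Lemma~\ref{lem:Invariance}.
  Let now $a$ have label $(P,\text{upper})$, and let
  $u\colon \ell_2^n \to Z$ be a contraction.
  By (R3), $Pu$ has a lifting $\hat u$ of norm at most $C$, whose range
  necessarily lies in $X_a$.
  Then
  \begin{gather*}
    \|(1-P)S_ZPue_k\| = \|(1-P)qS\hat ue_k\|
    \leq \dist(S\hat ue_k,X_a).
  \end{gather*}
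  So $(1-P)S_ZP$ is small as well, by the same lemma.
\end{proof}

\section{An application: theories of Banach spaces}
\label{sec:Theories}

We now forget the system and keep only the Banach space $X$.
Theories are taken in the language of pure Banach spaces of
\cite{BY}, which in the complex case includes multiplication by $i$.
By \cite[Section~4]{BY}, elementary equivalence in this setting is the
same as in Henson's logic.
We may therefore use the Keisler-Shelah Theorem in the form given in
\cite[Theorem~10.7]{HI}.

\begin{fct}
  \label{fct:KS}
  If $E$ and $E'$ are elementarily equivalent Banach spaces then
  $E_\cU$ and $E'_\cU$ are linearly isometric for some ultra-filter
  $\cU$.
\end{fct}

Together with Theorem~\ref{thm:Existence}, the next result proves the
theorem stated in the Introduction.

\begin{thm}
  \label{thm:Main}
  Let $X$ be the space of a rigid system.
  \begin{enumerate}
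  \item
    Every Fredholm operator on every model of $\Th(X)$ has index zero.
  \item
    For $m \neq n$, no model of $\Th(X \oplus_1 \bK^m)$ is isomorphic
    to a model of $\Th(X \oplus_1 \bK^n)$.
  \end{enumerate}
\end{thm}
\begin{proof}
  Let $S$ be a Fredholm operator on $E \equiv X$, and choose $\cU$ such
  that $E_\cU$ is isometric to $X_\cU$.
  The operator $S_\cU$ is Fredholm with the same index as $S$.
  By Lemma~\ref{lem:Preservation}, $X_\cU$ is the space of a rigid
  system, so this index is zero by Theorem~\ref{thm:Index}.

  For the second item, suppose that two such models are isomorphic.
  Isomorphisms pass to ultra-powers, and ultra-powers commute with
  adding a finite dimensional summand.
  Applying Fact~\ref{fct:KS} twice, we obtain models $M$ and $M'$ of
  $\Th(X)$ such that $M \oplus \bK^m$ is isomorphic to
  $M' \oplus \bK^n$.
  After a third application we may assume that $M = M'$.
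  The composition
  $M \to M \oplus \bK^m \to M \oplus \bK^n \to M$
  is then Fredholm of index $n - m$, so $m = n$.
\end{proof}

By the L\"owenheim-Skolem Theorem, $\Th(X)$ has separable models.
If $E$ is one, then $E_\cU \oplus \bK^m$ and $E_\cV \oplus \bK^n$ are
not isomorphic for any $m \neq n$ and any ultra-filters $\cU$ and
$\cV$, by the last step of the preceding proof.

\begin{cor}
  \label{cor:SB}
  There is a Banach space $E$ such that each of $E$ and $E \oplus \bK$
  is isomorphic to a complemented subspace of the other, while no
  ultra-power of $E$ is isomorphic to an ultra-power of $E \oplus \bK$.
\end{cor}
\begin{proof}
  Let $X$ be as in Theorem~\ref{thm:Existence}, and let $\cU$ be a non
  principal ultra-filter on $\mathbb N$.
  Then $X$ is a proper elementary subspace of $X_\cU$.
  Choose $\cV$ such that $M_0 = X_\cV$ is isometric to
  $M = (X_\cU)_\cV$.
  The ultra-power of the inclusion makes $M_0$ a proper elementary
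  subspace of $M$.

  It follows that $M$ embeds over $M_0$ into an ultra-power of $M_0$.
  Taking weak$^*$ limits, we obtain a contraction
  $r\colon M \to M_0^{**}$ which extends the canonical embedding of
  $M_0$.
  The composition of $r^{**}$ with the canonical projection
  $M_0^{****} \to M_0^{**}$ is a projection of $M^{**}$ onto its proper
  subspace $M_0^{**}$.
  Thus $E = M^{**}$ is isomorphic to $E \oplus E_1$ for some
  $E_1 \neq 0$, and so contains a complemented copy of $E \oplus \bK$.
  By Lemma~\ref{lem:Preservation}, $E$ is the space of a rigid system.
  Now apply Theorem~\ref{thm:Main}(ii) to $E$.
\end{proof}

The first paragraph of this proof applies to any infinite dimensional
space.
Every complete theory of infinite dimensional Banach spaces therefore
has a model which is isometric to a proper subspace of itself.
So the restriction to subspaces of finite codimension in our result
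cannot be removed.
Our construction leaves the following two questions open.

\begin{qst}
  Can the theory in Theorem~\ref{thm:Main} be chosen separably
  categorical, at least up to small perturbation of the norm?
\end{qst}

\begin{qst}
  Is there an infinite dimensional Banach space all of whose
  ultra-powers are indecomposable?
\end{qst}

\end{document}
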